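\documentclass{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\rC}{\widetilde{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\title{On the Zero-in-the-Spectrum Question for Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Laplacians on the universal cover of a finite complex belong to a uniform Roe algebra. The complex is called $l^2$-invisible if all of them are invertible. The coarse Baum--Connes conjecture rules this out for closed aspherical manifolds, and the zero-in-the-spectrum question for groups asks whether any finite aspherical complex can be $l^2$-invisible.

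We construct one. It is a non-positively curved cube complex of dimension three, and its fundamental group is hyperbolic and embeds in a right-angled Artin group. All homology of this group with coefficients in its reduced $C^*$-algebra, its von Neumann algebra or its uniform Roe algebra vanishes.

We also prove that no finite complex of dimension two is $l^2$-invisible, so the dimension is optimal.
\end{abstract}

\section{Introduction}

This paper concerns how much of the topology of a contractible space survives when its chain complex is completed in the $l^2$-norm. We show that none of it need survive, even if a hyperbolic group acts freely and cocompactly on the space.

\begin{definition}
Let $K$ be a finite connected CW complex with universal cover $Y$, and let $\partial$ be the boundary operator on the square summable cellular chains of $Y$. We call $K$ \emph{$l^2$-invisible} if the Laplacian $\Delta_p=\partial^*\partial+\partial\partial^*$ on $p$-chains is invertible for every $p\geq0$.
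\end{definition}

Equivalently, the unreduced $l^2$-homology of $Y$ is zero, or the homology of $K$ with coefficients in the von Neumann algebra of $\pi_1(K)$ is zero; see \cite[Chapter 12]{Luck}. This is much stronger than the vanishing of the $l^2$-Betti numbers. It is a homotopy invariant, so for aspherical $K$ it is a property of the fundamental group.

We first describe our results in these terms, and then relate them to Roe algebras.

\subsection*{Zero in the spectrum}

Gromov's zero-in-the-spectrum conjecture \cite{Gromov} predicts that a closed aspherical manifold is never $l^2$-invisible. Lott \cite{Lott} asked whether asphericity is needed. Farber and Weinberger \cite{FW} showed that it is, and Higson, Roe and Schick \cite{HRS} determined which fundamental groups occur. Their complexes are not aspherical: they use higher homotopy groups to cancel the homology of the fundamental group.

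There are also groups whose homology with von Neumann algebra coefficients vanishes. Oguni \cite{Oguni} found finitely presented ones, and Sauer and Thumann \cite{ST} found ones of type $F_\infty$. These groups have infinite cohomological dimension. What remains is the following question, for which see \cite[Chapter 12]{Luck} and \cite{ST}. As far as we know it has been open until now.

\begin{question}\label{question}
Can a finite aspherical complex be $l^2$-invisible?
\end{question}

\begin{theorem}\label{main}
There is a finite non-positively curved cube complex $K$ of dimension three that is $l^2$-invisible. Its fundamental group $G$ has the following properties:
\begin{itemize}
\item $H_p(G;M)=0$ for all $p\geq 0$ and every module $M$ over $C^*_r(G)$;
\item $G$ is word hyperbolic, and is a subgroup of a finitely generated right-angled Artin group.
\end{itemize}
\end{theorem}

The dimension cannot be lowered, even if one gives up asphericity.

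\begin{theorem}\label{two}
No finite connected complex of dimension at most two is $l^2$-invisible.
\end{theorem}

\subsection*{Roe algebras and the coarse Baum--Connes conjecture}

Let $X$ be the set of cells of $Y$, viewed as a metric space of bounded geometry. The operator $\partial$ has finite propagation on $l^2(X)$. It therefore lies in the uniform Roe algebra $C^*_u(X)$, which is the norm closure of the operators of finite propagation.

\v{S}pakula and Willett \cite{SW} proved that this algebra determines $X$ up to coarse equivalence among spaces with property A. That hypothesis has since been removed \cite{BBFKVW,MV,Vignati}. They were motivated by the problem of how closely the algebraic topology of a Roe algebra reflects that of the space \cite[Question 1.6]{SW}. In $K$-theory, the coarse Baum--Connes conjecture proposes an answer. Applied to the signature operator, it implies Gromov's conjecture; see \cite{Roe,Yu}. In homology, Theorem \ref{main} gives the opposite answer.

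\begin{corollary}
There is a uniformly contractible complex of bounded geometry that has property A and satisfies the coarse Baum--Connes conjecture, but for which $\partial+\partial^*$ is invertible in the uniform Roe algebra.
\end{corollary}

Indeed, hyperbolic groups have both properties \cite{HR,RoeHyp}. For this complex, then, the completion retains the coarse geometry and the coarse $K$-homology, while the chain complex becomes contractible.

We also obtain manifolds that are as close to aspherical as Gromov's conjecture allows.

\begin{corollary}\label{manifolds}
For each $n\geq6$ there is a closed Riemannian $n$-manifold whose universal cover is $(n-4)$-connected and has invertible Laplacian on $L^2$-forms of every degree. Such a manifold with $(n-3)$-connected universal cover would be aspherical.
\end{corollary}

\begin{remarks}
\begin{itemize}
\item We do not settle Gromov's conjecture for closed aspherical manifolds. Our result shows that a proof of it must use more than asphericity and compactness.
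\item We work with directed links in cube complexes, as in the Morse theory of Bestvina and Brady \cite{BB}. Our links are rationally acyclic and have large torsion. Links with torsion were used for another purpose in \cite{AOS}, and a connection between torsion and expansion in all degrees appears in work of Zung \cite{Zung}.
\item To make the complex finite we borrow from the theory of concurrency: event structures \cite{NPW}, and Zielonka's method of bounded time-stamps \cite{Zielonka,CMZ}. Finite concurrent systems are known to give non-positively curved, and even special, cube complexes \cite{AG,CC}. Those complexes may have vertices that the system never reaches, at which the links are uncontrolled. We need control at every vertex, so we give a complete construction.
\end{itemize}
\end{remarks}

\subsection*{Outline of the paper}

Section \ref{defsec} fixes terminology. Section \ref{ansec} uses the rapid decay property to reduce $l^2$-invisibility to a condition on links: the cycles that a link inherits from earlier vertices should have fillings of small norm.

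Section \ref{fillsec} builds links of this kind. Section \ref{infsec} fits them together in an infinite model, and Section \ref{finsec} replaces the model by a finite complex, proving Theorem \ref{main}. Section \ref{lowsec} proves Theorem \ref{two} and Corollary \ref{manifolds}.

\section{Definitions and notation}\label{defsec}

For a finite simplicial complex $L$, we write $\rC_*(L)$ for its reduced real chain complex, with the empty simplex in degree $-1$. The simplices form an orthonormal basis. A subcomplex is \emph{full} if it contains every simplex whose vertices it contains, and $L$ is \emph{flag} if any pairwise adjacent vertices span a simplex.

\begin{definition}
Let $J$ be a subcomplex of $L$. The pair $(L,J)$ is \emph{absorbing} if there is a linear map $h:\rC_*(L)\to\rC_{*+1}(L)$ such that
$$
\partial h+h\partial=1\quad\text{and}\quad\|hc\|\leq\tfrac16\|c\|\ \text{ for all }c\in\rC_*(J).
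$$
\end{definition}

A cube complex is \emph{non-positively curved} if its vertex links are flag complexes. Its universal cover is then CAT(0), and so contractible. A combinatorial map of such complexes is a \emph{local isometry} if it embeds each link as a full subcomplex. Local isometries are injective on fundamental groups. We refer to \cite{HW} for these facts and for Salvetti complexes of right-angled Artin groups.

\begin{definition}
A non-positively curved cube complex is \emph{directed} if its edges are oriented so that opposite sides of each square point the same way. We write $L(y)$ for the subcomplex of the link of a vertex $y$ spanned by the outgoing edges. If $a$ is an edge from $y$ to a vertex $ya$, then moving across $a$ identifies $\Lk(a,L(y))$ with a subcomplex of $L(ya)$. We say that this subcomplex is \emph{inherited along $a$}.
\end{definition}

\section{Analytic preliminaries}\label{ansec}

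A group $G$ acting freely and cocompactly on a CAT(0) cube complex has the \emph{rapid decay property}, by a theorem of Chatterji and Ruane \cite{CR}. This means that there is a polynomial $Q$ such that
\begin{equation}\label{rd}
\|f\|_{C^*_r(G)}\leq Q(R)\|f\|_{l^2(G)}
\end{equation}
whenever $f$ is supported in the ball of radius $R$ for a fixed word metric.

\begin{proposition}\label{criterion}
Let $K$ be a finite connected directed cube complex of dimension at most three, with fundamental group $G$. Suppose that for each vertex $s$ there is an absorbing pair $(L(s),J(s))$ in which $J(s)$ contains everything inherited along edges ending at $s$. Then the chain complex of $K$ with coefficients in $C^*_r(G)$ is contractible, and $K$ is $l^2$-invisible.
\end{proposition}

\begin{proof}
A cube of the universal cover $Y$ is specified by its initial vertex $y$ and a possibly empty simplex of $L(y)$. Thus $C_*(Y)=\bigoplus_y\rC_{*-1}(L(y))$. With suitable orientations $\partial=d+\delta$, where $d$ is the direct sum of the simplicial boundary maps and
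$$
\delta(y,[a_0,\dots,a_k])=-\sum_i(-1)^i\,(ya_i,[a_0,\dots,\widehat{a_i},\dots,a_k]).
$$
We have $d^2=\delta^2=d\delta+\delta d=0$. The absorbing pairs give a bounded $G$-equivariant operator $h$ with $dh+hd=1$. The image of $\delta$ lies in $\bigoplus_y\rC_*(J(y))$, and on this subspace $h$ has norm at most $1/6$.

Fix a cube $\tau$ with initial vertex $y_0$. Let $V$ be the set of vertices that can be reached from $y_0$ by directed paths. A directed path crosses each hyperplane at most once, so it is a combinatorial geodesic. Hence every edge that arrives at a vertex $y$ from $V$ joins $y$ to a vertex closer to $y_0$. In a CAT(0) cube complex such edges span a cube, so there are at most three of them.

Restrict $\delta$ to cubes with initial vertex in $V$. Its matrix then has at most three non-zero entries in each row and in each column, all equal to $\pm1$, so its norm is at most $3$. It follows that
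$$
\|(\delta h)^n\tau\|\leq3\|h\|\,2^{-(n-1)}\qquad(n\geq1).
$$

Now $(\delta h)^n$ is a matrix of fixed size over the group ring. Its entries are supported in a ball of radius $O(n)$, and we have just bounded their $l^2$-norms by $O(2^{-n})$. By line \eqref{rd}, $\delta h$ has spectral radius at most $1/2$. We may therefore define a matrix over $C^*_r(G)$ by
$$
H=h(1+\delta h)^{-1}=(1+h\delta)^{-1}h.
$$
As in the usual perturbation lemma, the relations $\delta\partial+\partial\delta=0$ and $\delta^2=0$ give
$$
(1+h\delta)(\partial H+H\partial)(1+\delta h)=\partial h+h\partial=(1+h\delta)(1+\delta h).
$$
So $\partial H+H\partial=1$. For an $l^2$-chain $c$, pairing this identity with $c$ gives $\|c\|\leq\|H\|(\|\partial c\|+\|\partial^*c\|)$, so the Laplacians are invertible.
\end{proof}

\section{Filling graphs}\label{fillsec}

Fix $m=3000$. Call a finite simplicial graph \emph{admissible} if it is connected, has at least one edge, has no cycle of length less than five, and has valence at most $2m$. This section is devoted to the following result.

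\begin{proposition}\label{fill}
There is a constant $D$ such that every admissible graph $J$ is a full subcomplex of a finite two-dimensional flag complex $L$ with the following properties.
\begin{itemize}
\item[(F1)] Every $4$-cycle in $L$ has a chord. If a vertex outside $J$ has two neighbours in $J$, then they are adjacent.
\item[(F2)] Every vertex link is connected and has at most $D$ vertices. Every edge lies in at least one and at most $2m$ triangles, and every edge of $J$ lies in exactly $m$.
\item[(F3)] The pair $(L,J)$ is absorbing.
\end{itemize}
\end{proposition}

We call $L$ a \emph{filling} of $J$. The idea is to spread each cycle of $J$ over many parallel copies. Filling the copies separately would create second homology, so we fill only their sum.

\begin{proof}
\emph{The underlying space.} Choose a spanning tree of $J$. Let $e_1,\dots,e_g$ be the remaining edges and $Z_1,\dots,Z_g$ the corresponding fundamental cycles. A prime will denote barycentric subdivision, both of $J$ and of its chains. Let $x_i$ be the midpoint of $e_i$, which lies on $Z_j$ only if $j=i$.

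Take the rooted $m$-ary tree of depth $t\geq1$, with root $o$ and $N=m^t$ leaves. Extend each leaf $\omega$ by a path $\omega=\omega_0,\omega_1,\dots,\omega_g$, and call the resulting tree $\Upsilon$. Let $\Upsilon_i$ be the subtree spanned by the $N$ vertices $\omega_i$. In the square complex $J'\times\Upsilon$, define a closed edge path $w_i$ as follows. It walks around the tree $\{x_i\}\times\Upsilon_i$, using each edge once in each direction, and on reaching $(x_i,\omega_i)$ it runs once around $Z_i'\times\{\omega_i\}$. The paths $w_i$ are pairwise disjoint and have length $O_J(N)$. Attach a disc $B_i$ along each $w_i$.

Now collapse one half of each edge of $J$ in the copy $J'\times\{o\}$, so that this copy becomes $J$. The collapse is a homotopy equivalence, and it turns some squares into triangles. Since $w_i$ is homologous to $NZ_i$ in $J'\times\Upsilon$, the resulting complex is acyclic over $\R$.

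\emph{The triangulation.} To \emph{collar} a polygon, add one interior vertex for each side, and join it to the two ends of that side and to the new vertices of the two adjacent sides. Collar each $B_i$ and triangulate the inner polygon in a zigzag. Cut each remaining square along a diagonal. This gives a simplicial complex $P$ in which $J$ is full.

We count the triangles on an edge of $P$. There are $m$ on an edge of $J$, and at most $m+1$ on an edge of any other copy of $J'$. There are at most $2m$ on an edge of $\{x\}\times\Upsilon$ if $x$ is a vertex of $J$, and at most four if $x$ is a midpoint. There are two on each remaining edge, and no edge has none. The link of a vertex is either a circle, or a subdivided complete bipartite graph with arcs added by the discs. So the links are connected, and their sizes are bounded in terms of $m$ alone.

Next bisect every edge of $P$ that is not in $J$. The $1$-skeleton becomes a graph with no cycle of length less than five, and each triangle becomes a pentagon or a hexagon with no chords. Collar each of these polygons and cone off the inner polygon. The result is $L$. Each triangle of $P$ has been cut into at most $18$ triangles, $J$ is full, and (F2) follows from the corresponding facts about $P$.

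Each triangulated pentagon or hexagon is a full subcomplex, is flag, and has no chordless $4$-cycle. Two boundary neighbours of one of its interior vertices are always adjacent. Any cycle of length three or four in $L$ passes through an interior vertex $z$ of some polygon. If the cycle leaves this polygon, then it has length four and the two neighbours of $z$ on it are boundary vertices, which gives a chord. Thus $L$ is flag and every $4$-cycle has a chord. A vertex outside $J$ that is not interior to a polygon has at most one neighbour in $J$. This proves (F1).

\emph{The contraction.} Let $\mu=\frac1N\sum_\omega\omega$, and let $\phi$ be the average of the paths in $\Upsilon$ from $o$ to the vertices $\omega$. Then
$$
\partial\phi=\mu-o,\qquad\|\phi\|^2=\sum_{j=1}^tm^{-j}<\frac1{m-1}.
$$
We regard cellular chains as chains of $L$ by collapsing and subdividing. For a chain $c$ in $J$ of degree $p\geq0$, put
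$$
Ac=c'\times\mu,\qquad h_1c=(-1)^{p+1}c'\times\phi.
$$
Put also $A\emptyset=\emptyset$ and $h_1\emptyset=0$. Then $\partial h_1+h_1\partial=1-A$ on $\rC_*(J)$. Each square is cut into at most $36$ triangles, so
$$
\|h_1\|^2\leq\frac{72}{m-1}<\frac1{36}.
$$

Fix a vertex $x_0$ of $J$, and write $[x_0,x]$ for paths in the spanning tree. Put $h_2\emptyset=x_0\times\mu$, and $h_2x=[x_0,x]'\times\mu$ for vertices $x$. Let $h_2$ vanish on the edges of the spanning tree, and put
$$
h_2e_i=\frac1N\Big(B_i+\sum_\omega Z_i'\times[\omega_0,\omega_i]\Big).
$$
The boundary of this chain is $Z_i'\times\mu$, so $\partial h_2+h_2\partial=A$. Each of the chains just defined has $O_J(N)$ non-zero coefficients, all of size $O(1/N)$. Hence $\|h_2\|=O_J(N^{-1/2})$, and $\|h_1+h_2\|\leq1/6$ when $t$ is large.

Set $h=h_1+h_2$ on $\rC_*(J)$. Extend $h$ to the other simplices $\tau$ by induction on dimension, choosing $h\tau$ with boundary $\tau-h\partial\tau$. This is possible because $L$ is acyclic over $\R$, and it proves (F3).
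\end{proof}

\section{An infinite model}\label{infsec}

In this section we grow a directed cube complex from a single vertex, filling at each vertex whatever is inherited there. We describe it combinatorially: its hyperplanes are called events, and its vertices are called configurations.

Events are created one at a time, and the words \emph{earlier} and \emph{later} refer to this order. Each event $e$ receives a \emph{root} $r(e)$, which is a configuration of earlier events, and is declared to \emph{cross} certain earlier events outside $r(e)$. Crossing is symmetric. We write $e'<e$ if $e'\in r(e)$.

A \emph{configuration} is a finite set $v$ of events that is closed downwards under $<$, and in which any two incomparable events cross. We write $T(v)$ for its set of maximal elements. An event $e\notin v$ is \emph{available} at $v$ if $v+e:=v\cup\{e\}$ is a configuration. This means that $r(e)\subseteq v$ and that $e$ crosses every element of $v\setminus r(e)$.

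At stage $0$, let $L_\emptyset$ be a filling of a single edge, and let $J_\emptyset$ have no vertices. The vertices of $L_\emptyset$ become events with empty root, crossing when they are adjacent. At stage $j\geq1$, consider each configuration $v$ of size $j$. Let $J_v$ be the graph whose vertices are the events from previous stages that are available at $v$, with crossing as adjacency. Choose a filling $L_v$ of $J_v$. The vertices of $L_v$ outside $J_v$ become new events with root $v$, and the edges of $L_v$ determine the new crossings.

Thus the vertices of $L_v$ are exactly the events available at $v$, and the vertices of $J_v$ are those whose root is not $v$. The next lemma is proved by induction along with the construction, and its last part shows that the construction can always continue.

\begin{lemma}\label{events}
\begin{enumerate}
\item Two crossing events have nested roots, and both are available at the larger root. If $p$ is the latest event of a configuration $v$, then $v\setminus r(p)=T(v)$.
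\item The crossing relation has no clique of size four and no chordless $4$-cycle.
\item If $v\neq\emptyset$, then $J_v=\bigcup_{e\in T(v)}\Lk(e,L_{v-e})$. This graph is admissible and has at most $3D$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion holds by construction. It implies that the roots of the events of a configuration form a chain, so they all lie in $r(p)$. This gives part 1.

Four pairwise crossing events would all lie in $L_{r(e)}$, where $e$ is the latest. This is impossible, as $L_{r(e)}$ is flag of dimension two. Now let $e$ be the latest event in a chordless $4$-cycle. Its two neighbours lie in $L_{r(e)}$, and by (F1) one of them has root $r(e)$. By part 1, the fourth event also lies in $L_{r(e)}$. This contradicts (F1).

Each link in part 3 is contained in $J_v$. Conversely, take a vertex or an edge of $J_v$. Its events have nested roots that are properly contained in $v$, so some $e\in T(v)$ lies outside these roots. The vertex or edge then belongs to $\Lk(e,L_{v-e})$. As $|T(v)|\leq3$, there are at most $3D$ vertices. Part 2 excludes short cycles: the same choice of $e$ would extend a triangle to a clique of size four, and so a $4$-cycle would be chordless.

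Each of the links is connected and has an edge. Any two of them meet, because for distinct $e,e'\in T(v)$ the edge $ee'$ of $L_{v-e-e'}$ lies in a triangle. So $J_v$ is connected.

Finally, a vertex $x$ of $J_v$ crosses at most two elements of $T(v)$. If it crosses only one, its valence is at most $2m$ by (F2). If it crosses both $e$ and $e'$, then the edge $xe$ lies in $J_{v-e}$ and the edge $xe'$ lies in $J_{v-e'}$. Each link then contributes $m$ to the valence of $x$.
\end{proof}

We use one fixed filling for each isomorphism class of graphs. There is then a bound $n$ on the number of vertices of $L_v$.

\subsection*{A finite alphabet}

Fix a finite oriented graph, whose vertices we call \emph{names}, with the following property. If $A$ and $B$ are disjoint sets of at most $n$ names each, then more than $n^2$ names outside $A\cup B$ receive an arrow from every element of $A$ and are joined to no element of $B$. A large random oriented graph has this property.

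When an event $e$ with root $v$ is created, we give it a \emph{list} $\ell(e)$, consisting of the names of the earlier events that it crosses. We also give it a name $\nu(e)$ such that:
\begin{itemize}
\item[(N1)] $\nu(x)\to\nu(e)$ for every $x\in T(v)$;
\item[(N2)] for every earlier vertex $x$ of $L_v$, the name $\nu(e)$ is not joined to $\nu(x)$ and does not belong to $\{\nu(x)\}\cup\ell(x)$.
\end{itemize}
This is possible provided that an element of $T(v)$ and an earlier vertex of $L_v$ never have the same name. That follows from a previous use of (N2) if they cross, and of (N1) if they do not.

The \emph{letter} of $e$ is $\lambda(e)=(\nu(e),\ell(e))$. It belongs to the finite set $\Lambda$ of pairs consisting of a name and a set of other names. Two letters \emph{commute} if the name of one is on the list of the other. In particular no letter commutes with itself, and crossing events have commuting letters.

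\begin{lemma}\label{letters}
Distinct vertices of $L_v$ have distinct names. Two distinct events in $L_v\cup T(v)$ cross if and only if their letters commute.
\end{lemma}

\begin{proof}
First note that
\begin{equation}\label{noarrow}
\text{no arrow joins two elements of }\{\nu(e)\}\cup\ell(e).
\end{equation}
Indeed, take two of the events concerned. If both lie in $J_{r(e)}$, they cross by (F1). If not, the later one has root $r(e)$. In either case (N2) applies to them.

If $x\in T(v)$ does not cross $e\in L_v$, then $x\in T(r(e))$, so $\nu(x)\to\nu(e)$. By line \eqref{noarrow}, their letters do not commute.

Suppose next that $e,e'\in L_v$ have roots that are not nested. Choose $x\in T(r(e'))\setminus r(e)$. Then $x$ crosses $e$, and $x$ is earlier than $e$ because $r(e)\not\subseteq r(x)$. Hence $\nu(x)\in\ell(e)$ and $\nu(x)\to\nu(e')$. By line \eqref{noarrow}, $\nu(e')\notin\{\nu(e)\}\cup\ell(e)$. The same holds with $e$ and $e'$ interchanged.

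Finally, suppose that the roots are nested and that $e'$ is earlier than $e$. Then $e'\in L_{r(e)}$, so $\nu(e)\notin\{\nu(e')\}\cup\ell(e')$ by (N2). This completes the proof of the first assertion. Applying that assertion to $r(e)$ shows that $\nu(e')\in\ell(e)$ only if the two events cross.
\end{proof}

The graph $J_v$ is therefore determined by its set of letters. We make all the choices at $v$ (the filling, the order of creation and the names) depend only on the sets of letters of $T(v)$ and $J_v$.

Let $\mathcal{M}$ be the monoid generated by $\Lambda$ subject to the commutation relations. Adding the events of a configuration one at a time spells a word. By Lemma \ref{letters}, the word determines the configuration, and the words for one configuration are exactly the representatives of one element of $\mathcal{M}$. We thus identify the configurations with a subset of $\mathcal{M}$ that is closed under taking prefixes. The letters of $T(v)$ are the possible last letters of $v$. If $B$ is a set of pairwise commuting letters, we write $vB$ for the product of $v$ with the elements of $B$.

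\section{A finite complex}\label{finsec}

In this section we prove Theorem \ref{main}. A vertex of $K$ will hold a bounded amount of information for each letter. The key point is that the conditions on this information involve only two letters at a time. This will make the links flag, but it will be enough to make every vertex look like a configuration.

\subsection*{Stamps, types and records}

An \emph{$a$-event} is an event with letter $a$. The $a$-events in a configuration $v$ form a chain under $<$. The largest, if there is one, is said to be \emph{current} at $v$.

For an event $p$, let $E(p)$ be the set of earlier events that are current or available at $r(p)$. It has at most $|\Lambda|+n$ elements. Define recursively $S_0(p)=\emptyset$,
$$
S_j(p)=\bigcup_{q\in E(p)}\big(\{i(q)\}\cup S_{j-1}(q)\big)\quad(j=1,2,3),\qquad i(p)=\min\big(\N\setminus S_3(p)\big).
$$
The \emph{stamp} of $p$ is $(i(p),S_1(p),S_2(p),S_3(p))$. There are finitely many stamps. Say that a stamp $(i,S_1,S_2,S_3)$ \emph{dominates} a stamp $(i',S_1',S_2',S_3')$ if $\{i'\}\cup S'_{j-1}\subseteq S_j$ for $j=1,2,3$. We will use the following three facts.
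\begin{itemize}
\item[(S1)] Domination has no directed cycle of length at most three, as such a cycle would give $i\in S_3$.
\item[(S2)] If $p$ and $q$ are current at $v$ and $q$ is earlier, then $q\in E(p)$. So the stamp of $p$ dominates that of $q$.
\item[(S3)] If an $a$-event $q$ is current at $v$ and an $a$-event $p$ is available at $v$, then $q\in E(p)$. So their stamps differ.
\end{itemize}

Call a function $F$ from configurations to a finite set \emph{local} if $F(v)$ determines which letters are available at $v$, and if for $v\neq\emptyset$ the value $F(v)$ is determined by the set $\{(\lambda(e),F(v-e))\mid e\in T(v)\}$. Extend $F$ to the rest of $\mathcal{M}$ by a new value $\bot$. The \emph{$F$-future} of $v$ is the function $w\mapsto F(vw)$ on $\mathcal{M}$.

\begin{lemma}\label{futures}
If $F$ is local, then there are only finitely many $F$-futures.
\end{lemma}

\begin{proof}
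For any $z\neq1$ in $\mathcal{M}$, the value $F(z)$ is determined by the pairs $(a,F(za^{-1}))$, where $a$ runs over the last letters of $z$.

Fix a configuration $v$. Consider pairs $(x,y)$ in $\mathcal{M}$ such that $x$ is a suffix of $v$, $|x|\leq|y|$, and each letter of $x$ commutes with each letter of $y$. We claim that $F(vx^{-1}y)=\bot$ if $|x|\geq4$. Otherwise Lemma \ref{letters} shows that $vy$ is a configuration in which all events of $x$ cross all events of $y$. By Lemma \ref{events} there are two non-crossing events in $x$ and two in $y$, and these form a chordless $4$-cycle. This is a contradiction.

Suppose now that we know the suffixes of $v$ of length at most four, and the values $F(vx^{-1}y)$ for $|x|=|y|\leq3$. There are finitely many possibilities for these data. They determine $F(vx^{-1}y)$ for all our pairs, by induction on $|y|-|x|$: removing a last letter $a$ from $vx^{-1}y$ replaces $(x,y)$ either by $(x,ya^{-1})$ or by $(ax,y)$, where in the second case $ax$ is a suffix of $v$ and $a$ commutes with the letters of $y$. Taking $x=1$ completes the proof.
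\end{proof}

We apply this twice. Let $F_0(v)$ consist of the letters of $T(v)$, together with the letters and stamps of the current events and of the available events. Because of the way we made our choices, $F_0$ is local. Let $\sigma(v)$ be the $F_0$-future of $v$, and define the \emph{type} of an event $p$ to be
$$
\kappa(p)=(\lambda(p),\sigma(r(p))).
$$
Let $F_1(v)$ consist of $\sigma(v)$, together with the types of the current events and of the available events. This is again local. Let $\Sigma(v)$ be the $F_1$-future of $v$, and define the \emph{record} of $p$ to be
$$
\rho(p)=(\lambda(p),\Sigma(r(p))).
$$

There are finitely many records. A record determines a type, and a type determines a stamp. We write $\kappa_c(v)$ for the type of the current $c$-event at $v$, with $\kappa_c(v)=\bot$ if there is none. Note that $\sigma(vw)$ depends only on $\sigma(v)$ and $w$, and similarly for $\Sigma$. Note also that $\sigma(v)$ determines whether the available $a$-event has root $v$: this happens exactly when $a$ commutes with no letter of $T(v)$.

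For $A\subseteq\Lambda$, let $v_A$ be the smallest configuration containing the events of $v$ with letters in $A$. Let $\Lambda_a$ be the set of letters that do not commute with $a$, so that $a\in\Lambda_a$.

\begin{lemma}\label{decode}
\begin{enumerate}
\item The family $(\kappa_c(v))_{c\in A}$ determines $\sigma(v_A)$. If $v_A\neq\emptyset$, it also determines the letter of the latest event of $v_A$.
\item The letter $a$ is available at $v$ if and only if it is available at $v_{\Lambda_a}$. In that case the available $a$-event has root $v_{\Lambda_a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The configuration $v_A$ is empty exactly when the whole family is $\bot$. Otherwise its maximal events are current at $v$ and have letters in $A$. By (S2), the stamps identify the letter of its latest event $q$. By Lemma \ref{events} and (S3), a letter $c\in A$ occurs in $T(v_A)$ exactly when the stamp of the current $c$-event (or its absence) is not the same at $v$ and at $r(q)$. Since $\kappa(q)$ gives this information at $r(q)$, we can find the set $B$ of letters of $T(v_A)$. Then $\sigma(v_A)=\sigma(r(q)B)$ is determined as well.

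Let $e$ be an $a$-event available at $v$. The letters of $v\setminus r(e)$ commute with $a$, and those of $T(r(e))$ do not. Hence $r(e)=v_{\Lambda_a}$. Conversely, by Lemma \ref{letters} an $a$-event available at $v_{\Lambda_a}$ stays available as the remaining events of $v$ are added.
\end{proof}

\subsection*{States}

Let $x$ be either $\bot$ or a record with letter $c$. We regard the type of $\bot$ as $\bot$. A record $\rho(p)$ \emph{sees $x$ at $c$} if the type of $x$ is $\kappa_c(r(p))$, or if $c$ commutes with $\lambda(p)$ and $x$ has the type of a $c$-event available at $r(p)$. This depends only on $\rho(p)$, on $c$ and on the type of $x$, so we also speak of seeing a type.

\begin{definition}
An \emph{entry} at $a\in\Lambda$ is either $\bot$ or a record with letter $a$. Two entries at distinct letters are \emph{compatible} if one of the following holds:
\begin{itemize}
\item both are $\bot$;
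\item one is $\bot$, and the other is a record that sees it;
\item both are records, and one of them sees the other and has a stamp dominating that of the other.
\end{itemize}
A \emph{state} is a family $s=(s_a)_{a\in\Lambda}$ of pairwise compatible entries. A configuration $u$ \emph{realises} $s$ if $s_a$ has type $\kappa_a(u)$ for every $a$.
\end{definition}

There are finitely many states, and the family with all entries $\bot$ is one of them.

\begin{lemma}\label{realise}
Every state is realised by a configuration.
\end{lemma}

\begin{proof}
If all entries are $\bot$, use the empty configuration. Otherwise, by (S1), domination linearly orders the records in $s$. The greatest one, say $s_a=\rho(p)$, sees all the other entries. Put $r=r(p)$, and let $A$ be the set of letters $c\neq a$ for which $s_c$ does not have type $\kappa_c(r)$. Each $c\in A$ commutes with $a$, and $s_c$ has the type of an event $k_c$ available at $r$.

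Suppose that two letters $c,d\in A$ do not commute, and say that $s_c$ sees $s_d$. Write $s_c=\rho(k')$. Then $\kappa_d(r(k'))=\kappa(k_d)$. As $\sigma(r(k'))=\sigma(r(k_c))$, there is a current $d$-event at $r(k_c)$ with the same stamp as $k_d$. The letters of $r\setminus r(k_c)$ commute with $c$, so this event is still current at $r$. This contradicts (S3).

Hence the letters in $A\cup\{a\}$ commute pairwise, and $raA$ is a configuration realising $s$.
\end{proof}

Let $u$ realise $s$. By Lemma \ref{decode}, $\sigma(u)$ depends only on $s$. Hence so does the pair $(L_u,J_u)$, viewed as a pair of complexes on sets of letters. We denote it by $(L(s),J(s))$.

For $a\in L(s)$ we define a family $sa$, which differs from $s$ only at $a$. Let $w=u_{\Lambda_a}$. If $w=\emptyset$, put $w'=\emptyset$. Otherwise let $q$ be the latest event of $w$, let $b$ be its letter, and let $B$ be the set of letters of $T(w)$, so that $w=r(q)B$. Choose $q'$ with $s_b=\rho(q')$, and put $w'=r(q')B$. Since $\sigma(r(q'))=\sigma(r(q))$, this is a configuration, and $\sigma(w')=\sigma(w)$. In both cases there is an $a$-event $e'$ with root $w'$, and we set
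$$
(sa)_a=\rho(e')=(a,\Sigma(w')).
$$
By Lemma \ref{decode}, this does not depend on the choices made, and moreover:
\begin{itemize}
\item[($*$)] both whether $a\in L(s)$, and the value of $(sa)_a$, depend only on the entries of $s$ at letters in $\Lambda_a$.
\end{itemize}

\begin{lemma}\label{move}
The family $sa$ is a state, and it is realised by $ua$.
\end{lemma}

\begin{proof}
Let $e$ be the $a$-event available at $u$. It has root $w$ and the same type as $e'$. So the entries of $sa$ have the types of the current events at $ua$, and (S2) gives the required dominations. It remains to check that the appropriate one of $\rho(e')$ and $s_c$ sees the other, for each $c\neq a$. Let $k$ be the current $c$-event at $u$, if there is one.

\emph{Case 1: $k$ is absent or is earlier than $e$.} We must show that $\rho(e')$ sees $\kappa_c(u)$. If $w=\emptyset$, then $e'=e$ and this is clear. Otherwise write $r=r(q)$ and $r'=r(q')$. We claim that one of the following holds:
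\begin{itemize}
\item[(i)] $k$ is absent or is current at $r$, and $\kappa_c(r')=\kappa_c(u)$;
\item[(ii)] for some $B_0\subseteq B$, the event $k$ is available at $rB_0$, and an event $k'$ of the same type is available at $r'B_0$.
\end{itemize}
If $k$ is $q$ or is later than $q$, then $r\subseteq r(k)\subseteq w$. So $r(k)=rB_0$ for some $B_0\subseteq B$, and (ii) holds because $\sigma(rB_0)=\sigma(r'B_0)$.

If $k$ is absent or is earlier than $q$, then $s_b=\rho(q')$ sees $\kappa_c(u)$. When $k$ is absent this gives (i). Otherwise some event $k'$ of type $\kappa(k)$ is current or available at $r'$, while $k$ is current or available at $r$ by (S2). As $\sigma(r)=\sigma(r')$, fact (S3) shows that both are current or both are available. This gives (i), or (ii) with $B_0=\emptyset$, and proves the claim.

In situation (i) we have $c\notin B$, so $\kappa_c(w')=\kappa_c(u)$. In situation (ii), if $k\in w$ then $c\in B\setminus B_0$, and $k'$ is current at $w'$. If instead $k\notin w$, then $k$ crosses $e$ and all events of $w\setminus rB_0$. Then $c$ commutes with $a$ and with the letters of $B\setminus B_0$, so $k'$ is available at $w'$. In each case $\rho(e')$ sees $\kappa_c(u)$.

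\emph{Case 2: $k$ is later than $e$.} Now $k$ crosses $e$, so $e$ is available at $r(k)$ and $w\subseteq r(k)$. Write $s_c=\rho(k')$, and let $d\in\Lambda_a$. The current $d$-event at $u$, if any, lies in $w$. It is therefore current at $r(k)$ and earlier than $k$, so $s_c$ sees its type. If there is no such event, $s_c$ sees $\bot$ at $d$. Since $\sigma(r(k'))=\sigma(r(k))$, fact (S3) now gives $\kappa_d(r(k'))=\kappa_d(r(k))$.

This holds for all $d\in\Lambda_a$. By Lemma \ref{decode}, an $a$-event of type $\kappa(e)$ is available at $r(k')$. Hence $s_c$ sees $\rho(e')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The complex.} By ($*$), if $a,c\in L(s)$ commute, then $sac$ and $sca$ are defined and equal. We may therefore form a finite cube complex whose vertices are the states, with one cube for each state $s$ and each simplex $A$ of $L(s)$. The vertices of this cube are the states $sA_0$ with $A_0\subseteq A$. Orient each edge from $s$ to $sa$. Let $K$ be a connected component. It has dimension three.

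Let $\Gamma$ be the finite graph whose vertices are the pairs $(a,x)$ with $x$ an entry at $a$. Two pairs are adjacent if their letters commute and their entries are compatible. Label the edge from $s$ to $sa$ by $(a,s_a)$. Opposite sides of a square have the same label, and adjacent sides have adjacent labels. So the labels define a map from $K$ to the Salvetti complex of $\Gamma$. This map is injective on the vertices of each link, since an edge is determined by its label together with either its initial or its terminal vertex.

Take a set of edges at a state $s$ with pairwise adjacent labels. Say the incoming ones have labels $(a,x_a)$ for $a\in A$, and the outgoing ones have letters in $B$. Define $t$ by replacing $s_a$ with $x_a$ for all $a\in A$. The entries $x_a$ are compatible with each other by assumption. Each $x_a$ is compatible with each unchanged entry, because the two occur together at the initial vertex of an incoming edge. Hence $t$ is a state.

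By ($*$), $A\cup B$ is a simplex of $L(t)$, and $tA=s$. The given edges therefore span a cube, and this cube is unique because its initial vertex must be $t$. So each link of $K$ embeds as a full subcomplex of the link of the Salvetti complex. It follows that $K$ is non-positively curved, and that $G=\pi_1(K)$ embeds in the right-angled Artin group of $\Gamma$.

\emph{Invisibility.} Each pair $(L(s),J(s))$ is absorbing, by (F3). By Lemma \ref{move} and part 3 of Lemma \ref{events}, the complex inherited along the edge from $s$ to $sa$ lies in $J(sa)$. Proposition \ref{criterion} shows that $K$ is $l^2$-invisible and that its chain complex over $C^*_r(G)$ is contractible. As $K$ is aspherical, the statement about $H_*(G;M)$ follows.

\emph{Hyperbolicity.} We claim that in any chordless $4$-cycle in a link of $K$, some two opposite vertices are both incoming edges. If not, the incoming edges of the cycle span a cube. Realise its initial vertex, and use Lemma \ref{move} to move across it. We obtain a configuration $v$ and four events in $L_v\cup T(v)$. An outgoing edge is adjacent to another edge in the link exactly when their letters commute. By Lemma \ref{letters}, the four events form a chordless $4$-cycle, contradicting Lemma \ref{events}.

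Suppose that the universal cover $Y$ is not hyperbolic. Then its $1$-skeleton contains isometrically embedded square grids of every size; see \cite{Genevois}. Take one of side length seven, and let $I$ and $I'$ be the convex hulls of two adjacent sides. Every hyperplane of $I$ crosses every hyperplane of $I'$, so $Y$ contains $I\times I'$.

The seven hyperplanes of $I$ are partially ordered by nesting, and antichains have size at most three. So there are hyperplanes $H_1<H_2<H_3$, each an immediate successor of the previous one. For $j=1,2$, the hyperplanes $H_j$ and $H_{j+1}$ are dual to two edges of $I$ with a common vertex. These two vertices lie on opposite sides of $H_2$, so at one of them the edge dual to $H_2$ is outgoing. Thus $I$ has a vertex with two edges that span no square and are not both incoming. The same is true of $I'$. The corresponding vertex of $I\times I'$ contradicts the claim.
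\end{proof}

\section{Low dimensions and manifolds}\label{lowsec}

The fillings in Section \ref{fillsec} depend on dividing by large integers. In low degrees the following lemma rules out anything similar. We write $H^*_c(Y;\Z)$ for the cohomology of finitely supported integer cochains.

\begin{lemma}\label{integral}
Let $Y$ be the universal cover of a finite connected complex. If $\Delta_0$, $\Delta_1$ and $\Delta_2$ are invertible, then $H^p_c(Y;\Z)=0$ for $p\leq2$.
\end{lemma}

\begin{proof}
Write $d$ for the coboundary operator. The hypothesis implies that $Y$ is infinite, so $H^0_c(Y;\Z)=0$. It also implies that every $l^2$-cocycle of degree one or two is the coboundary of an $l^2$-cochain.

Let $\alpha$ be a finitely supported integer cocycle of degree one or two, and write $\alpha=d\beta$ with $\beta$ real and square summable. In degree one, $\beta$ is a function that is constant modulo $\Z$ and tends to zero at infinity. It is therefore integer valued and finitely supported.

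In degree two, $\beta$ is a cocycle modulo $\Z$. As $Y$ is simply connected, there is a real function $\varphi$ on the vertices such that $\beta-d\varphi$ is integer valued. Put $u=e^{2\pi i\varphi}$. Then $|du|\leq2\pi|\beta|$, so $du$ is an $l^2$-cocycle. Hence $u-z$ is square summable for some constant $z$, which must have modulus one.

Adding a constant to $\varphi$, we may assume that $z=1$. Changing $\varphi$ by integers, we may also assume that $|\varphi|\leq1/2$. Then $4|\varphi|\leq|u-1|$, so $\varphi$ is square summable. The integer cochain $\beta-d\varphi$ is now square summable, hence finitely supported, and its coboundary is $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Suppose that $K$ is $l^2$-invisible and has dimension at most two. By Lemma \ref{integral}, the finitely supported integer cochains on $Y$ form an exact complex. This is a bounded complex of finitely generated free $\Z[\pi_1(K)]$-modules, so it is contractible. Its dual, the integer chain complex of $Y$, is then contractible too. This contradicts $H_0(Y;\Z)=\Z$.
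\end{proof}

\begin{proof}[Proof of Corollary \ref{manifolds}]
For a closed Riemannian manifold, invertibility of all the Laplacians on $L^2$-forms of the universal cover is equivalent to $l^2$-invisibility of a triangulation; see \cite{Lott} or \cite[Chapter 12]{Luck}.

Embed a triangulation of the complex $K$ from Theorem \ref{main} in $\R^{n+1}$. Let $W$ be a smooth regular neighbourhood, and let $M=\partial W$. As $K$ has codimension $n-2$, the pair $(W,M)$ is $(n-3)$-connected. So $\pi_1(M)=G$, and the universal cover of $M$ is $(n-4)$-connected. The chain complex of $W$ over $C^*_r(G)$ is contractible. By Poincar\'e--Lefschetz duality so is that of $(W,M)$, and hence so is that of $M$.

Now let $M$ be any $l^2$-invisible closed $n$-manifold, with universal cover $\widetilde M$. Lemma \ref{integral} and Poincar\'e duality give $H_p(\widetilde M;\Z)=0$ for $p\geq n-2$. If $\widetilde M$ is also $(n-3)$-connected, then it is contractible.
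\end{proof}

\end{document}
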